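\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Rk}{Remark}
\newtheorem{Exam}{Example}

\begin{document}

\title[Finite-time stabilization of multidimensional waves]{Finite-time stabilization of the multidimensional wave equation by a memoryless boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension $d\ge2$, the wave equation on a bounded domain can be brought to rest in finite time by a linear, time-independent boundary condition without memory. The condition reads $\partial_\nu u+au+\Lambda u_t=0$, where $\Lambda$ is a bounded operator from $H^{1/2}$ to $H^{-1/2}$. It may act on any part of the boundary that satisfies the geometric control condition in some time $T_0$. The problem is well posed in the energy space, and extinction is achieved by any prescribed time $T>2T_0$. The factor $2$ cannot be lowered in general, whereas the time $T_0$ is reached if the feedback may also read the interior state. These results follow from an abstract theorem: for conservative systems with compact resolvent and infinitely many boundary channels, finite-time stabilization by a boundary condition is equivalent to controllability.
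\end{abstract}

\maketitle

\section{Introduction}

A linear evolution equation is \emph{finite-time stable} if its semigroup vanishes from some time on. This never happens for a linear ODE, but it does for a vibrating string: every solution of
\be\label{string}
u_{tt}=u_{xx}\ \text{ in }(0,1),\qquad u(0,t)=0,\qquad u_x(1,t)+u_t(1,t)=0
\ee
is zero for $t\ge2$. The \emph{transparent} condition at $x=1$ is linear, does not depend on time, has no memory, and involves only boundary values.

The study of such disappearing solutions goes back to Majda \cite{Ma}, and the one-dimensional theory is by now well developed. Nonhomogeneous strings are treated in \cite{CZ} and networks of $2\times 2$ systems in \cite{PR}. Alabau-Boussouira, Perrollaz and Rosier \cite{APR} stabilized any tree of strings in finite time with one damper at each node, and showed by examples that uncontrolled reflections can destroy this property. For first-order hyperbolic systems on an interval, finite-time stabilizing state feedbacks are built in \cite{CVKB,CHO,CN19}; see the survey \cite{HO}.

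In dimension $d\ge2$, the known results give up either the extinction or one of the features of \eqref{string}. A local damping yields exponential decay under the geometric control condition \cite{BLR}. However, for $\partial_\nu u+u_t=0$ on a boundary of positive mean curvature, no nonzero solution vanishes in finite time \cite{Re}. Gramian feedbacks use the whole state and yield any finite decay rate \cite{Ko,Ur,Ng}. Finite-time stabilization has been obtained by nonlinear distributed feedbacks \cite{PCR} and, for other equations, by time-dependent feedbacks in the spirit of \cite{CN17}. Exact nonreflecting conditions give extinction in odd dimensions by Huygens' principle, but they act on the whole boundary and are nonlocal in time \cite{EM,Ha}. To our knowledge, no analogue of \eqref{string} was known for any bounded domain of dimension $d\ge2$, not even for a ball.

Our purpose is to show that such an analogue exists as soon as the geometry allows the waves to be controlled. Let $\Omega\subset\R^d$ be a smooth bounded connected open set with boundary $\Gamma$. Let $a\in C^\infty(\Gamma)$ be nonnegative, with $\Gamma_0:=\{a>0\}\neq\emptyset$. We equip $X=H^1(\Omega)\times L^2(\Omega)$ with the energy norm
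\be\label{norm}
\|(u,v)\|^2=\int_\Omega\big(|\nabla u|^2+|v|^2\big)+\int_\Gamma a|u|^2 .
\ee
Our hypothesis is the usual observability inequality: for some $T_0>0$ and $C>0$, the solutions of $u_{tt}=\Delta u$ with $\partial_\nu u+a(u+u_t)=0$ on $\Gamma$ satisfy
\be\label{obs}
\|(u,u_t)(0)\|^2\le C\int_0^{T_0}\!\!\int_\Gamma a|u_t|^2 .
\ee
By Bardos, Lebeau and Rauch \cite[Section 5]{BLR}, this holds under the \emph{geometric control condition}: $\Gamma$ has no contact of infinite order with its tangents, and every generalized ray meets $(0,T_0)\times\Gamma_0$ at a nondiffractive point. The main result is the following.

\begin{thm}\label{thm1}
Let $d\ge2$ and assume \eqref{obs}. For every $T>2T_0$ there is a bounded linear operator $\Lambda:H^{1/2}(\Gamma)\to H^{-1/2}(\Gamma)$ with the following properties.
\begin{enumerate}
\item[(i)] $\Lambda f$ depends only on $f|_{\Gamma_0}$ and is supported in $\overline{\Gamma_0}$.
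\item[(ii)] The system
\be\label{closed}
u_{tt}=\Delta u\ \text{ in }\Omega,\qquad \partial_\nu u+au+\Lambda u_t=0\ \text{ on }\Gamma
\ee
is well posed in $X$. That is, $(u,v)\mapsto(v,\Delta u)$, with domain
\[
\{(u,v)\in H^1(\Omega)^2;\ \Delta u\in L^2(\Omega),\ \partial_\nu u+au+\Lambda v=0\},
\]
generates a strongly continuous semigroup on $X$.
\item[(iii)] Every solution of \eqref{closed} with initial data in $X$ vanishes for $t\ge T$.
\end{enumerate}
\end{thm}

Outside $\overline{\Gamma_0}$ the boundary is perfectly reflecting, and the term $au$ rules out constant solutions. The factor $2$ is optimal in general. If the feedback may read the state inside $\Omega$, we shall obtain extinction at time $T_0$ itself. The operator $\Lambda$ is nonlocal along $\Gamma_0$ and comes from an infinite iteration. We do not claim that it makes the energy monotone, nor that it reproduces propagation in free space.

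The mechanism has no counterpart for $d=1$, where Theorem \ref{thm1} is false. A harmonic function $h$ that oscillates rapidly along $\Gamma_0$ has an $L^2$ norm much smaller than its energy norm. Hence $\varphi(t)h$ almost solves the wave equation for any slowly varying $\varphi$, and the amplitude $\varphi$ can be both driven and measured at the boundary. The wave thus carries infinitely many memory cells. We first build a boundary controller with memory, and then store its state in these cells. There are two difficulties: the cells already hold part of the initial data, and they work only approximately, while extinction is an exact property.

The plan is as follows. Section 2 sets up an abstract framework for boundary conditions. In Section 3 we prove finite-time extinction in that framework and deduce Theorem \ref{thm1}. Section 4 examines the sharpness of the result.

\section{Boundary conditions and well-posedness}

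Hilbert spaces are separable, and either all real or all complex. Semigroups are strongly continuous. We fix a Hilbert space $X$, an operator $A$ and a closed subspace $H\subset X$ such that
\be\label{hyp}
A\text{ is skew-adjoint with compact inverse},\qquad H\cap D(A)=\{0\},\qquad \dim H=\infty .
\ee
The \emph{minimal operator} $L_0$ is the restriction of $A$ to $A^{-1}(H^\perp)$. The \emph{maximal operator} $L$ is given by
\[
D(L)=D(A)+H,\qquad L(x+h)=Ax\quad (x\in D(A),\ h\in H).
\]
A vector $y$ is orthogonal to $D(L_0)$ if and only if $A^{-1}y\in H$, so $L_0$ is densely defined. Moreover, $L_0^*z=-f$ means that $z-A^{-1}f\in H$. Therefore $L=-L_0^*$.

A \emph{solution} of $x'=\pm Lx$ is a continuous map $x:[0,\infty)\to X$ such that
\[
\tfrac{d}{dt}\la x(t),y\ra=\mp\la x(t),L_0y\ra\qquad\forall y\in D(L_0).
\]
An operator $G\subset L$ is called a \emph{state feedback}. It is called a \emph{boundary condition} if in addition $L_0\subset G$. It is \emph{well posed} if it generates a semigroup on $X$. The following description is due to Vishik \cite{Vi}.

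\begin{lem}\label{lem1}
Let $G\subset L$ have an inverse in $\cL(X)$. Then $K:=G^{-1}-A^{-1}$ maps $X$ into $H$, and
\[
D(G)=\{x\in D(L);\ x-A^{-1}Lx=KLx\}.
\]
Furthermore, $G$ is a boundary condition if and only if $K=0$ on $H^\perp$.
\end{lem}

\begin{proof}
We have $LK=0$ and $\ker L=H$. A vector $x\in D(L)$ lies in $D(G)$ if and only if $x=G^{-1}Lx$. Finally, $L_0^{-1}$ is the restriction of $A^{-1}$ to $H^\perp$.
\end{proof}

Let $\Sigma$ be a semigroup on a Hilbert space $W$, with generator $\cG$. We call $J\in\cL(W,X)$ a \emph{left map} for $\Sigma$ if $J\Sigma(\cdot)w$ solves $x'=Lx$ for all $w\in W$. We call $\Psi\in\cL(X,W)$ a \emph{right map} if $\Psi^*\Sigma(\cdot)^*w$ solves $x'=-Lx$ for all $w\in W$. By differentiation at $t=0$ and density, these properties are equivalent to, respectively,
\be\label{maps}
J\cG\subset LJ,\qquad\qquad \Psi L_0\subset\cG\Psi .
\ee
Since $L$ and $\cG$ are closed, left maps and right maps form vector spaces that are closed under strong limits. If a left map $J$ is invertible, then $J\cG J^{-1}$ is a well-posed state feedback. If moreover $J^{-1}$ is a right map, it is a well-posed boundary condition.

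We say that $\pm L$ is \emph{null controllable in time} $T$ if there are a semigroup $\Sigma$ on a Hilbert space $W$, with $\Sigma(T)=0$, and a surjective $J\in\cL(W,X)$ such that $J\Sigma(\cdot)w$ solves $x'=\pm Lx$ for all $w\in W$.

\begin{Rk}\label{rk1}
This follows from null controllability in the usual sense. Consider a well-posed linear system with state space $X$ and controls $g\in L^2(0,\infty;U)$, whose trajectories solve $x'=\pm Lx$, and suppose that every state can be driven to $0$ in time $T$. Let $W$ be the closed subspace of those $(x_0,g)\in X\times L^2(0,T;U)$ for which $x(T)=0$, with $g$ extended by zero. Then take $\Sigma(t)(x_0,g)=(x(t),g(t+\cdot))$ and $J(x_0,g)=x_0$.
\end{Rk}

\begin{Exam}[The wave equation]\label{ex1}
Let $d\ge2$, let $X$ be the energy space with the norm \eqref{norm}, and put $\beta u=\partial_\nu u+au$. The operator $A(u,v)=(v,\Delta u)$, defined on the pairs $(u,v)\in H^1(\Omega)^2$ with $\Delta u\in L^2(\Omega)$ and $\beta u=0$, is skew-adjoint with compact inverse. For $g\in H^{-1/2}(\Gamma)$, let $\cN g\in H^1(\Omega)$ be the harmonic function with $\beta\cN g=g$. Then
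\[
\la(\cN g,0),(\phi,\psi)\ra=\la g,\phi|_\Gamma\ra,
\]
and $\|(\cN g,0)\|$ is equivalent to $\|g\|_{H^{-1/2}}$. Let $\cV$ be the closure of $L^2(\Gamma_0)$ in $H^{-1/2}(\Gamma)$, and let $H=\{(\cN g,0);\ g\in\cV\}$. Since $d\ge2$, \eqref{hyp} holds. We have $L(u,v)=(v,\Delta u)$ and
\begin{gather*}
H^\perp=\{(\phi,\psi)\in X;\ \phi|_{\Gamma_0}=0\},\qquad D(L_0)=\{(u,v)\in D(A);\ v|_{\Gamma_0}=0\},\\
D(L)=\{(u,v)\in H^1(\Omega)^2;\ \Delta u\in L^2(\Omega),\ \beta u\in\cV\}.
\end{gather*}
For $x=(u,v)\in D(L)$ we have $x-A^{-1}Lx=(\cN\beta u,0)$. By Lemma \ref{lem1}, an invertible state feedback is therefore described by
\be\label{state}
\partial_\nu u+au+F(v,\Delta u)=0,
\ee
where $F\in\cL(X,\cV)$ is defined by $(\cN Fy,0)=-Ky$. For a boundary condition, $F(\phi,\psi)$ depends only on $\phi|_{\Gamma_0}$. In that case $F(\phi,\psi)=\Lambda(\phi|_\Gamma)$ for some $\Lambda\in\cL(H^{1/2}(\Gamma),\cV)$ satisfying (i) in Theorem \ref{thm1}, and \eqref{state} becomes the condition in \eqref{closed}.

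Let us check that \emph{under \eqref{obs}, both $L$ and $-L$ are null controllable in time $T_0$}. Consider the wave equation with $\beta u+au_t=ag$, where $g(t)\in U=L^2(\Gamma_0;a\,d\sigma)$. Classical solutions satisfy
\[
\frac d{dt}\|(u,u_t)\|^2=2\int_\Gamma a(g-u_t)u_t\le\|g\|_U^2-\|u_t\|_U^2 .
\]
This is a well-posed system in $X$, with $u_t|_{\Gamma_0}\in L^2(0,\infty;U)$; see \cite{WT}. Its trajectories are limits of classical ones, so they solve $x'=Lx$. If $S_a$ is the semigroup obtained for $g=0$, then \eqref{obs} gives $\|S_a(T_0)\|<1$. We now use Russell's time-reversal argument \cite{Ru}. With $\vartheta(u,v)=(u,-v)$ and $z\in X$, put
\[
x(t)=S_a(t)z-\vartheta S_a(T_0-t)\vartheta S_a(T_0)z,\qquad 0\le t\le T_0 .
\]
Both terms are trajectories, the control of the second being twice its boundary velocity. We have $x(T_0)=0$, and $x(0)=z-(\vartheta S_a(T_0))^2z$ ranges over all of $X$. So Remark \ref{rk1} applies to $L$. Since $\vartheta L\vartheta=-L$, the same conclusion holds for $-L$.
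\end{Exam}

\section{Finite-time extinction}

\begin{thm}\label{thm2}
Assume \eqref{hyp}.
\begin{enumerate}
\item[(i)] If $L$ and $-L$ are null controllable in times $T_+$ and $T_-$, then for every $T>T_++T_-$ there is a well-posed boundary condition $G$ with $e^{TG}=0$.
\item[(ii)] Conversely, if a well-posed boundary condition satisfies $e^{TG}=0$, then $L$ and $-L$ are null controllable in time $T$.
\item[(iii)] There is a well-posed state feedback $G$ with $e^{TG}=0$ if and only if $L$ is null controllable in time $T$.
\end{enumerate}
\end{thm}

A generator with $e^{TG}=0$ is invertible. Hence Theorem \ref{thm1} follows from (i) and Example \ref{ex1}. Likewise, (iii) gives a feedback of the form \eqref{state} for which all waves vanish at time $T_0$.

\begin{Rk}
Let $x'=Ax+Bg$ be exactly controllable in time $T_0$, with $B$ admissible, and let $H$ be the closure of the range of $A^{-1}B$. If \eqref{hyp} holds, then Remark \ref{rk1} and time reversal show that Theorem \ref{thm2} applies with $T_\pm=T_0$. For instance, the Schr\"odinger equation with Dirichlet control is exactly controllable in $H^{-1}(\Omega)$ in every time under the geometric control condition \cite{Le}. For $d\ge2$ it is thus stabilized by a boundary condition in any prescribed time.
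\end{Rk}

\noindent\emph{Proof of Theorem \ref{thm2}.}
For (ii), take $J=I$ with the semigroups $e^{tG}$ and $e^{tG^*}$, noting that $G\subset L$ and $G^*\subset L_0^*=-L$. The same argument gives the necessity in (iii). The other assertions rest on three lemmas. The first one provides the memory cells.

\begin{lem}\label{lem2}
Let $\Sigma$ be a semigroup on $W$ with $\Sigma(T)=0$. Let $N$ be a Hilbert space, $P\in\cL(W,N)$ and $Q\in\cL(N,W)$. Let $H'\subset H$ be a closed subspace of infinite dimension, and let $\eta>0$. Then there are an isometry $V:N\to X$ with range in $H'$, a left map $J$ and a right map $\Psi$ such that
\[
\|J-VP\|\le\eta,\qquad \|\Psi-QV^*\|\le\eta .
\]
\end{lem}

\noindent\emph{Proof of Lemma \ref{lem2}.}
Let $h\in H$, $r=A^{-1}h$ and $c\in D(\cG^{*2})$. For $w\in W$, put $\varphi(t)=\la\Sigma(t)w,c\ra$ and
\[
Ew=\varphi(0)h+\varphi'(0)r+\int_0^T\varphi''(t)e^{-tA}r\,dt .
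\]
If $w\in D(\cG)$, then $\varphi\in C^3$ and $\varphi''(T)=0$. Since $Lh=0$ and $Lr=h$, an integration by parts gives
\[
LEw=\varphi'(0)h+\varphi''(0)r+\int_0^T\varphi'''(t)e^{-tA}r\,dt=E\cG w .
\]
Thus $E$ is a left map, and $\|E-\la\cdot,c\ra h\|\le C(c)\|A^{-1}h\|$. As $D(\cG^{*2})$ is dense, we obtain the following. For any $c\in W$ and $\varepsilon>0$, the operator $\la\cdot,c\ra h$ is within $\varepsilon$ of a left map for every unit vector $h\in H$ with $\|A^{-1}h\|$ small enough. Replacing $(A,L,\Sigma)$ by $(-A,-L,\Sigma^*)$ and taking adjoints, we get the same statement for $\la\cdot,h\ra c$ and right maps.

Let $(e_j)_{j\ge1}$ be an orthonormal basis of $N$. Since $A^{-1}$ is compact, every subspace of infinite dimension contains unit vectors $h$ with $\|A^{-1}h\|$ arbitrarily small. We can therefore choose inductively orthonormal vectors $h_j\in H'$ such that $\la\cdot,P^*e_j\ra h_j$ is within $2^{-j}\eta$ of a left map and $\la\cdot,h_j\ra Qe_j$ is within $2^{-j}\eta$ of a right map. Put $Ve_j=h_j$. These operators of rank at most one sum strongly to $VP$ and $QV^*$. The corresponding left and right maps sum strongly to the required $J$ and $\Psi$.\qed

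\medskip
From now on, $p$ and $q$ denote the projections of a direct sum onto its summands $X$ and $N$, so that $p^*$ and $q^*$ are the inclusions.

Let us finish the proof of (iii). Let $J$ be a surjective left map for $\Sigma$, with $\Sigma(T)=0$. We may assume that $N:=\ker J$ has infinite dimension, by adding to $\Sigma$ the shift on $L^2(0,T)$ and extending $J$ by zero. Up to an isomorphism, $W=X\oplus N$ and $J=p$. Lemma \ref{lem2} gives successively isometries $V_k:N\to H$ with mutually orthogonal ranges such that $2V_1q$ is within $1/4$ of a left map, and $2V_{k+1}V_k^*p$ is within $2^{-k-2}$ of a left map for $k\ge1$. Let $X_1$ be the closed span of these ranges. The operator
\[
V=V_1q+\sum_{k\ge1}V_{k+1}V_k^*p
\]
maps $X_1\oplus N$ unitarily onto $X_1$ and vanishes on $X\ominus X_1$. Hence $p+2V:W\to X$ has an inverse of norm at most $1$. It lies within $1/2$ of a left map, which is therefore invertible. This proves (iii).

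We turn to (i), and fix $T>T_++T_-$. We now need an invertible left map whose inverse is \emph{exactly} a right map. By \eqref{maps}, the product $Z=J\Psi$ of a left map and a right map satisfies
\be\label{toep}
\la ZL_0x,y\ra+\la Zx,L_0y\ra=0\qquad\forall x,y\in D(L_0),
\ee
and so does $Z=I$. The next lemma is a quantitative converse. It will supply both the initial controller and all later corrections. Its first step borrows a device from the lifting theory of Toeplitz forms \cite{CS}, and its second step is modelled on observer-based control.

\begin{lem}\label{lem3}
There is a constant $C_0$ with the following property. For every $Z\in\cL(X)$ satisfying \eqref{toep}, there are a semigroup $\Sigma$ on a Hilbert space $M$, a left map $J$ and a right map $\Psi$ such that
\[
J\Psi=Z,\qquad\Sigma(T)=0,\qquad\sup_{t\ge0}\|\Sigma(t)\|\le C_0,\qquad\|J\|,\ \|\Psi\|\le C_0\|Z\|^{1/2}.
\]
\end{lem}

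\noindent\emph{Proof of Lemma \ref{lem3}.}
The case $Z=0$ is trivial, so by homogeneity we may assume $\|Z\|=1/2$.

\emph{Step 1: a unitary realization.} Let $E$ be $X\times X$ with the equivalent inner product
\[
\la x,x'\ra+\la y,y'\ra+\la Zx,y'\ra+\la y,Zx'\ra .
\]
By \eqref{toep}, $B=L_0\oplus L_0$ is skew-symmetric in $E$. The operator $B\oplus(-B)$ in $\tilde E=E\oplus E$ has equal deficiency indices, so it has a skew-adjoint extension $\cA$. We view $E$ as the first summand of $\tilde E$. The isometries $\iota_1x=(x,0)$ and $\iota_2y=(0,y)$ from $X$ into $E$ satisfy $\iota_kL_0\subset\cA\iota_k$ and $\iota_2^*\iota_1=Z$. Put $Y(t)=\iota_2^*e^{t\cA}\iota_1$. Then
\be\label{bisol}
Y(0)=Z,\qquad Y(\cdot)z\text{ solves }x'=Lx,\qquad Y(\cdot)^*z\text{ solves }x'=-Lx\qquad(z\in X).
\ee

\emph{Step 2: truncation in time.} Call \emph{kernel of length} $\tau$ any $\cL(X)$-valued function $t\mapsto\alpha\Sigma(t)\gamma$, where $\Sigma$ is a semigroup on a Hilbert space with $\Sigma(\tau)=0$, and $\alpha,\gamma$ are bounded. Direct sums show that a sum of kernels of length $\tau$ is a kernel of length $\tau$. The convolution of two kernels $\alpha_k\Sigma_k\gamma_k$ of lengths $\tau_k$ ($k=1,2$) is a kernel of length $\tau_1+\tau_2$. Indeed, it is obtained from the upper right entry of the semigroup generated by
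\[
\begin{pmatrix}\cG_1&\gamma_1\alpha_2\\0&\cG_2\end{pmatrix}.
\]

Let $(\Sigma_\pm,J_\pm)$ be given by the null controllability of $\pm L$, and let $R_\pm$ be a bounded right inverse of $J_\pm$. Put $Y_+=J_+\Sigma_+R_+$ and $Y_-=(J_-\Sigma_-R_-)^*$. These are kernels of lengths $T_+$ and $T_-$.

Let $\varepsilon=T-T_+-T_-$, and let $\chi$ be a smooth real function equal to $1$ near $0$ and to $0$ on $[\varepsilon,\infty)$. For $j=0,1,2$, the function $Y_j=\chi^{(j)}Y$ is a kernel of length $\varepsilon$. To see this, take the contraction semigroup $f\mapsto e^{t\cA}f(t+\cdot)$ on $\{f\in H^1(0,\infty;\tilde E);\ f=0\text{ on }[\varepsilon,\infty)\}$, with $\alpha f=\iota_2^*f(0)$ and $\gamma x=\chi^{(j)}(\cdot)\iota_1x$. Consequently
\[
\tilde Y=Y_0-Y_+*Y_1-Y_1*Y_-+Y_+*Y_2*Y_-
\]
is a kernel $\tilde\alpha\tilde\Sigma\tilde\gamma$ of length $T$, and $\|\tilde\alpha\|$, $\|\tilde\gamma\|$, $\sup_t\|\tilde\Sigma(t)\|$ are bounded independently of $Z$.

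We claim that $\tilde Y$ satisfies \eqref{bisol}. Clearly $\tilde Y(0)=Z$. Denote by a hat the Laplace transform at $s\in\R$. Integration by parts gives
\begin{align*}
(s-L)\hat Y_+&=I,&(s-L)\hat Y_0&=Z+\hat Y_1,&(s-L)\hat Y_1&=\hat Y_2&&\text{on }X,\\
\hat Y_-(s-L_0)&=I,&\hat Y_0(s-L_0)&=Z+\hat Y_1,&\hat Y_1(s-L_0)&=\hat Y_2&&\text{on }D(L_0).
\end{align*}
The transform $\mathcal Y=\hat Y_0-\hat Y_+\hat Y_1-\hat Y_1\hat Y_-+\hat Y_+\hat Y_2\hat Y_-$ of $\tilde Y$ therefore satisfies
\begin{align*}
(s-L)\mathcal Y&=Z+\hat Y_1-\hat Y_1-\hat Y_2\hat Y_-+\hat Y_2\hat Y_-=Z&&\text{on }X,\\
\mathcal Y(s-L_0)&=Z+\hat Y_1-\hat Y_+\hat Y_2-\hat Y_1+\hat Y_+\hat Y_2=Z&&\text{on }D(L_0).
\end{align*}
The second identity means that $(s+L)\mathcal Y^*=Z^*$. The claim follows from the injectivity of the Laplace transform.

\emph{Step 3: a minimal realization.} Let $W'$ be the closed span of the vectors $\tilde\Sigma(t)\tilde\gamma x$, and let $W''=\{w\in W';\ \tilde\alpha\tilde\Sigma(\cdot)w=0\}$. Both spaces are invariant under $\tilde\Sigma$. On $M=W'/W''$, the operators $\tilde\Sigma,\tilde\alpha,\tilde\gamma$ induce $\Sigma,J,\Psi$, with no larger norms and with $J\Sigma(t)\Psi=\tilde Y(t)$. By construction, the vectors $\Sigma(t)\Psi x$ span a dense subspace of $M$, and so do the vectors $\Sigma(t)^*J^*x$.

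For $w=\Sigma(t)\Psi x$, the function $J\Sigma(\cdot)w=\tilde Y(t+\cdot)x$ solves $x'=Lx$. Hence $J$ is a left map. For $w=\Sigma(t)^*J^*x$, the function $\Psi^*\Sigma(\cdot)^*w=\tilde Y(t+\cdot)^*x$ solves $x'=-Lx$. Hence $\Psi$ is a right map. Finally, $J\Psi=\tilde Y(0)=Z$.\qed

\medskip
Fix a Hilbert space $N$ of infinite dimension. A semigroup $S$ on $X\oplus N$ is called a \emph{dynamic boundary condition} if $S(T)=0$, $p$ is a left map and $p^*$ is a right map. The space $N$ is the memory of the controller.

A dynamic boundary condition exists. Indeed, apply Lemma \ref{lem3} to $Z=I$, and arrange as before that $\ker J$ has infinite dimension. Then transport $\Sigma$ by the isomorphism $w\mapsto(Jw,w-\Psi Jw)$ from $M$ onto $X\oplus\ker J\simeq X\oplus N$.

The last lemma moves part of the memory into $X$, at the cost of some new memory.

\begin{lem}\label{lem4}
There is an absolute constant $C_1$ with the following property. Let $S$ be a dynamic boundary condition, let $H'\subset H$ be a closed subspace of infinite dimension, and let $\delta>0$. Then there are a semigroup $\Sigma$ on a Hilbert space $M$, with $\Sigma(T)=0$ and $\sup_t\|\Sigma(t)\|\le C_0$, and two isomorphisms $\Theta,\Xi:X\oplus N\oplus M\to X\oplus N$ such that:
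\begin{enumerate}
\item[(a)] $\Xi(S\oplus\Sigma)\Xi^{-1}$ is a dynamic boundary condition, and $\|\Xi-\Theta\|+\|\Xi^{-1}-\Theta^{-1}\|\le\delta$;
\item[(b)] $\|\Theta^{\pm1}\|\le C_1$, and $\Theta$ is the identity on $X\ominus H'$ and maps $H'\oplus N\oplus M$ onto $H'\oplus N$;
\item[(c)] $\|q\Theta q^*\|\le\frac12$ and $\|q\Theta^{-1}q^*\|\le\frac12$.
\end{enumerate}
\end{lem}

\noindent\emph{Proof of Lemma \ref{lem4}.}
\emph{Step 1: a factorization.} There are $D_1,\dots,D_m\in\cL(N)$ such that
\be\label{fact}
D_j^2=0,\qquad (I-D_m)\cdots(I-D_1)=\tfrac14I
\ee
(compare \cite{FS}). Indeed, the matrix $\mathrm{diag}(\frac14,4)$ has determinant one, so it is a product of triangular matrices with unit diagonal. Hence, if $N$ is the orthogonal sum of two subspaces of infinite dimension, which may then be identified, the operator equal to $\frac14$ on the first and to $4$ on the second is a product of operators $I-D$ with $D^2=0$. Now split $N$ into three orthogonal subspaces of infinite dimension, and write
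\[
\tfrac14I=\mathrm{diag}(\tfrac14,\tfrac14,4)\,\mathrm{diag}(\tfrac14,4,\tfrac14)\,\mathrm{diag}(4,\tfrac14,\tfrac14).
\]
Each factor is of the preceding type, which proves \eqref{fact}. Let $\Pi_j$ be the orthogonal projection onto $(\ker D_j)^\perp$. Then $D_j\Pi_j=D_j$ and $\Pi_jD_j=0$.

\emph{Step 2: an approximate change of variables.} Let $0<\eta\le1$, and split $H'$ into $m$ orthogonal subspaces $H'_j$ of infinite dimension. Given an isometry $V_j:N\to X$ with range in $H'_j$, define an automorphism of $X\oplus N$ by
\[
\theta_j(x,n)=(x+V_j\Pi_jn,\ n-D_jn-D_jV_j^*x).
\]
Its inverse is
\[
\theta_j^{-1}(x,n)=(x-V_j\Pi_jn,\ n+D_jV_j^*x).
\]
Put $\sigma_0=I$ and $\sigma_j=\theta_j\sigma_{j-1}$. Then
\[
p\sigma_j=p\sigma_{j-1}+V_j(\Pi_jq\sigma_{j-1}),\qquad
\sigma_j^{-1}p^*=\sigma_{j-1}^{-1}p^*+(\sigma_{j-1}^{-1}q^*D_j)V_j^* .
\]
The operators in parentheses do not depend on $V_j$. Applying Lemma \ref{lem2} to $S$ with accuracy $\eta/m$, we choose $V_1,\dots,V_m$ in turn, and obtain a left map $J_1$ and a right map $\Psi_1$ for $S$ with
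\be\label{approx}
\|J_1-p\sigma_m\|\le\eta,\qquad\|\Psi_1-\sigma_m^{-1}p^*\|\le\eta .
\ee
The ranges of the $V_j$ are mutually orthogonal. So the terms $D_jV_j^*x$ vanish in the computation of $\sigma_m^{\pm1}(0,n)$, and \eqref{fact} gives
\[
q\sigma_mq^*=\tfrac14I,\qquad q\sigma_m^{-1}q^*=I .
\]
Put $\sigma=(I_X\oplus2I_N)\sigma_m$. Then $q\sigma^{\pm1}q^*=\frac12I$, and \eqref{approx} holds with $\sigma$ in place of $\sigma_m$. Moreover, $\sigma$ is the identity on $X\ominus H'$, maps $H'\oplus N$ onto itself, and satisfies $\|\sigma^{\pm1}\|\le C_1$ for an absolute constant $C_1$.

\emph{Step 3: correction of the error.} The operator $Z=I-J_1\Psi_1$ satisfies \eqref{toep}, and $\|Z\|\le(2C_1+1)\eta$. Let $M,\Sigma,J_2,\Psi_2$ be given by Lemma \ref{lem3} for this $Z$. Put
\[
J(w,w')=J_1w+J_2w',\qquad\Psi x=(\Psi_1x,\Psi_2x)\qquad(w\in X\oplus N,\ w'\in M).
\]
These are a left map and a right map for $S\oplus\Sigma$, and $J\Psi=I$. Choose a unitary operator $\mathcal U:N\oplus M\to N$, and put $\Theta=(I_X\oplus\mathcal U)(\sigma\oplus I_M)$. Then (b) and (c) hold, and
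\[
\|J-p\Theta\|+\|\Psi-\Theta^{-1}p^*\|\le C\eta^{1/2},
\]
where $C$ denotes constants depending only on $C_0$ and $C_1$. Define
\[
\Xi z=\big(Jz,\ q\Theta(z-\Psi Jz)\big),\qquad z\in X\oplus N\oplus M .
\]
Since $q\Theta\Psi=q\Theta(\Psi-\Theta^{-1}p^*)$, we have $\|\Xi-\Theta\|\le C\eta^{1/2}$. For $\eta$ small enough, $\Xi$ is thus invertible and the estimate in (a) holds. Finally, $p\Xi=J$ and $\Xi\Psi=p^*$. Hence $p$ and $p^*$ are a left map and a right map for $\Xi(S\oplus\Sigma)\Xi^{-1}$.\qed

\medskip
We can now prove (i). The iteration below absorbs the whole memory into $X$, in the spirit of the absorption theorems of operator theory \cite{Vo}.

Choose mutually orthogonal closed subspaces $H_1,H_2,\dots$ of $H$, all of infinite dimension, and numbers $\delta_k>0$ to be fixed below. Start from a dynamic boundary condition $S_0$. For $k\ge1$, apply Lemma \ref{lem4} to $(S_{k-1},H_k,\delta_k)$. This gives $M_k,\Sigma_k,\Theta_k,\Xi_k$ and the dynamic boundary condition $S_k=\Xi_k(S_{k-1}\oplus\Sigma_k)\Xi_k^{-1}$. Put
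\[
W_k=X\oplus N\oplus M_{k+1}\oplus M_{k+2}\oplus\cdots\qquad(k\ge0).
\]
We regard $\Theta_k$ and $\Xi_k$ as isomorphisms from $W_{k-1}$ onto $W_k$, equal to the identity on $M_l$ for $l>k$. Define
\[
\Phi_k=\Xi_k\cdots\Xi_1:W_0\to W_k,\qquad\Theta_{k,j}=\Theta_k\cdots\Theta_{j+1}:W_j\to W_k,
\]
with $\Phi_0=I$ and $\Theta_{k,k}=I$. Since the $\Sigma_k$ are uniformly bounded, $\Sigma=S_0\oplus\Sigma_1\oplus\Sigma_2\oplus\cdots$ is a semigroup on $W_0$, and $\Sigma(T)=0$. We have $\Phi_k\Sigma\Phi_k^{-1}=S_k\oplus\Sigma_{k+1}\oplus\cdots$. Hence $p\Phi_k$ is a left map and $\Phi_k^{-1}p^*$ is a right map for $\Sigma$, and $(p\Phi_k)(\Phi_k^{-1}p^*)=I$.

We first study $\Theta_{k,j}$. Let $w=(x,n_j,w_{j+1},w_{j+2},\dots)\in W_j$, and let $x_l$ be the projection of $x$ on $H_l$. In the computation of $\Theta_{k,j}w$, the factor $\Theta_l$ replaces the components $(x_l,n_{l-1},w_l)$ by a pair $(y_l,n_l)\in H_l\oplus N$ and leaves the others unchanged. By (b) and (c),
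\begin{align}
\|n_l\|&\le\tfrac12\|n_{l-1}\|+C_1\|(x_l,w_l)\|,&\|y_l\|&\le C_1\|(x_l,n_{l-1},w_l)\|,\label{fw}\\
\|n_{l-1}\|&\le\tfrac12\|n_l\|+C_1\|y_l\|,&\|(x_l,w_l)\|&\le C_1\|(y_l,n_l)\|.\label{bw}
\end{align}
By Young's inequality and the estimates on the left, $(\sum_{l=j}^k\|n_l\|^2)^{1/2}$ is at most $(2+2C_1)\|w\|$, and also at most $(2+2C_1)\|\Theta_{k,j}w\|$. The estimates on the right then give
\be\label{C2}
\|\Theta_{k,j}^{\pm1}\|\le C_2\qquad(0\le j\le k),
\ee
with an absolute constant $C_2\ge1$.

By \eqref{fw}, the infinite sequences $(n_l)$ and $(y_l)$ are square summable. So $p\Theta_{k,j}w$ converges as $k\to\infty$, while the remaining part $(n_k,w_{k+1},\dots)$ of $\Theta_{k,j}w$ tends to zero. With \eqref{C2}, this yields
\be\label{below}
\lim_{k\to\infty}\|p\Theta_{k,0}w\|\ge C_2^{-1}\|w\|\qquad\forall w\in W_0 .
\ee
If $y\in X$ is orthogonal to all but finitely many $H_l$, then $\Theta_{k,j}^{-1}p^*y$ is constant for large $k$. Such vectors are dense, so $\Theta_{k,j}^{-1}p^*$ also converges strongly as $k\to\infty$.

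Since $C_2$ is absolute, we may choose $\delta_k=2^{-k}/(4C_2^3)$ from the start. By telescoping,
\begin{align*}
\Phi_k&=\Theta_{k,0}+\sum_{j=1}^k\Theta_{k,j}(\Xi_j-\Theta_j)\Phi_{j-1},\\
\Phi_k^{-1}&=\Theta_{k,0}^{-1}+\sum_{j=1}^k\Phi_{j-1}^{-1}(\Xi_j^{-1}-\Theta_j^{-1})\Theta_{k,j}^{-1}.
\end{align*}
An induction gives $\|\Phi_k^{\pm1}\|\le2C_2$ and $\|\Phi_k-\Theta_{k,0}\|\le1/(2C_2)$. In both sums the $j$-th term has norm at most $2C_2^2\delta_j$. By dominated convergence, the strong limits
\[
J=\lim_{k\to\infty}p\Phi_k,\qquad\Psi=\lim_{k\to\infty}\Phi_k^{-1}p^*
\]
exist. They are a left map and a right map for $\Sigma$, and $J\Psi=I$. By \eqref{below}, $\|Jw\|\ge\|w\|/(2C_2)$. Thus $J$ is an isomorphism from $W_0$ onto $X$, with inverse $\Psi$. The generator of $J\Sigma(t)J^{-1}$ is the required boundary condition, and Theorem \ref{thm2} is proved.\qed

\section{Sharpness of Theorem \ref{thm1}}

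\subsection{The extinction time}
A boundary condition has to wait for a wave to reach $\Gamma_0$ before it can act on it. The next example shows that this may double the time.

Let $0<\rho<1$ and $\Omega=\{x\in\R^3;\ \rho<|x|<1\}$, with $a=1$ on the outer sphere and $a=0$ on the inner one. Every ray meets the outer sphere at a nondiffractive point within time $2\sqrt{1-\rho^2}$. So \eqref{obs} holds with $T_0=2$, and Theorem \ref{thm1} applies to every $T>4$.

\begin{prop}
In this geometry, a well-posed boundary condition $G$ can satisfy $e^{TG}=0$ only if $T\ge4(1-\rho)$. In particular, the factor $2$ in Theorem \ref{thm1} cannot be replaced by a smaller number.
\end{prop}

\begin{proof}
Put $\ell=1-\rho$ and $\xi=|x|-\rho$. Let $0<\delta<\ell$, and let $f\in C_c^\infty(\ell-\delta,\ell)$ be nonnegative and nonzero. Let $g$ solve $g'+g/\rho=f'-f/\rho$, with $g=0$ on $(-\infty,\ell-\delta]$. Then
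\be\label{tail}
g(t)=-\frac2\rho\,e^{-t/\rho}\int_\R e^{\tau/\rho}f(\tau)\,d\tau\qquad\text{for }t\ge\ell .
\ee
The function $u_*=\big(f(t+\xi)+g(t-\xi)\big)/|x|$ solves the wave equation, with the Neumann condition on the inner sphere. For $0\le t\le t_0:=2\ell-\delta$ it vanishes near the outer sphere, so that $(u_*,\partial_tu_*)(t)\in D(L_0)$. Since $L_0\subset G$, the orbit $(u,u_t)$ of $e^{tG}$ with the same initial data satisfies $u=u_*$ for $t\le t_0$.

Let $w(\xi,t)$ be $|x|$ times the spherical mean of $u$. As the orbit stays in $D(G)\subset D(L)$, the function $w$ is a $C^1$ solution of $w_{tt}=w_{\xi\xi}$ on $(0,\ell)$, with $w_\xi=w/\rho$ at $\xi=0$. By finite speed of propagation, $w=f(t+\xi)+g(t-\xi)$ as long as $t+\xi\le t_0+\ell$. The Riemann invariant $w_t-w_\xi$ is constant along the lines $t-\xi=\mathrm{const}$. Hence, by \eqref{tail},
\[
(w_t-w_\xi)(\xi,\,t_0+\ell+\xi)=2g'(t_0+\ell)\ne0\qquad(0<\xi<\ell).
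\]
It follows that $T\ge t_0+2\ell=4\ell-\delta$. Letting $\delta\to0$ gives the bound, and letting $\rho\to0$ gives the last assertion.
\end{proof}

\subsection{The other assumptions}
Three short observations show that the remaining features of Theorem \ref{thm1} are also needed.

\begin{Rk}[Geometry]
Suppose that the conclusion of Theorem \ref{thm1} holds. Then no ray with transversal reflections can avoid $\overline{\Gamma_0}$ for a time longer than $T$. Indeed, solutions satisfy the Neumann condition outside $\overline{\Gamma_0}$, so a singularity placed on such a ray would still be present after time $T$, by the reflection of singularities \cite[Chapter XXIV]{Ho}.
\end{Rk}

\begin{Rk}[Dimension]
Let $\Omega=(0,1)$, $a(0)=0$ and $a(1)=1$. Then \eqref{obs} holds for large $T_0$, and $\Lambda$ is a number. The function $e^{st}\cosh(sx)$ solves \eqref{closed} whenever
\[
e^{2s}\big((\Lambda+1)s+1\big)+(\Lambda-1)s+1=0 .
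\]
The left-hand side is entire of order one and is not of the form $e^{c_1s+c_2}$. It therefore has a zero, whatever $\Lambda$ is. So Theorem \ref{thm1} fails for $d=1$, and the condition $\dim H=\infty$ cannot be dropped from \eqref{hyp}.
\end{Rk}

\begin{Rk}[Unboundedness of $\Lambda$]
The operator $\Lambda$ in Theorem \ref{thm1} cannot be bounded on $H^{1/2}(\Gamma)$. Otherwise, the operator $K$ of Lemma \ref{lem1} would factor through the embedding $H^{1/2}(\Gamma)\subset H^{-1/2}(\Gamma)$, and would belong to the Schatten class $\mathfrak S_r$ for $d-1<r<d$. Then $G^{-1}=A^{-1}+K$ would be compact and quasinilpotent, with Hermitian part in $\mathfrak S_r$. By Matsaev's theorem \cite[Chapter III]{GK}, such an operator belongs to $\mathfrak S_r$ when $1<r<\infty$. This would give $A^{-1}\in\mathfrak S_r$, contrary to Weyl's law for the Laplacian.
\end{Rk}

\end{document}
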